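\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title[Positive energy with negative cosmological constant]
{The Horowitz--Myers inequality and anti-de Sitter positive energy for general initial data}
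\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy inequality conjectured by Horowitz and Myers for initial data sets satisfying the dominant energy condition, in every dimension $n\ge3$. The data need not be time symmetric or maximal, the inequality includes a momentum term, and the manifold may have arbitrary other complete ends. From this we derive a positive energy theorem with angular momentum for asymptotically anti-de Sitter initial data, again in every dimension and with no spin assumption. The proof is a dimension descent which begins with a marginally outer trapped surface and treats the singular set of each slice as an additional end.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hypersurface proofs of the positive mass theorem can be localized to a single end. Lesourd, Unger, and Yau \cite{LUY} and Lee, Lesourd, and Unger \cite{LLU} showed that the other ends only need to be complete. The second of these papers also identified the $\mu$-bubbles used for this purpose as marginally outer trapped surfaces (MOTS) of an auxiliary initial data set. Arbitrary ends have since become a tool in their own right. By turning the singular set of a minimal hypersurface into an end, Bi, Hao, He, Shi, and Zhu \cite{BHHSZ} proved the positive mass theorem up to dimension $19$, and Brendle and Wang \cite{BW} proved it in all dimensions. Versions for asymptotically flat and hyperboloidal initial data followed \cite{HKLZ,Ts}.

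Much less is known when the cosmological constant is negative. For an initial data set $(M^n,g,k)$ the energy and momentum densities are then
\[
\mu=\tfrac12\bigl(R_g+n(n-1)-|k|^2+(\tr k)^2\bigr),\qquad J=\Div k-d\tr k,
\]
and the \emph{dominant energy condition} (DEC) is $\mu\ge|J|$. Two problems stand out.

The first is the conjecture of Horowitz and Myers \cite{HM} that the AdS soliton, whose energy is negative, has the least energy among solutions with its toroidal infinity. Brendle and Hung \cite{BH1,BH2} proved the Riemannian version, for metrics with $R_g\ge-n(n-1)$ and $3\le n\le7$. However, the DEC does not give this scalar curvature bound when $\tr k\neq0$.

The second is the positive energy theorem for data asymptotic to anti-de Sitter space. For spin manifolds it is due to Maerten \cite{Ma} and Chru\'sciel, Maerten, and Tod \cite{CMT}. The nonspin case is recorded as open in \cite{HKLZ}.

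Our main result addresses the first problem. A \emph{toroidal end} is modeled on the metric $z^{-2}(dz^2+\delta)$ as $z\to0$, where $\delta$ is the flat metric on a torus $T=\R^{n-1}/\Lambda$. It has an energy $E$ and a momentum $P\in\R^{n-1}$. Precise definitions are in Section \ref{sec:prelim}. We write $\Lambda_0$ for the kernel of $\Lambda=\pi_1(T)\to\pi_1(M)$.

\begin{thm}[Spacetime Horowitz--Myers inequality]\label{thm:HM}
Let $(M^n,g,k)$, $n\ge3$, be a complete initial data set which satisfies the DEC and has at least one toroidal end.
\begin{enumerate}
\item If $\Lambda_0$ is generated by a vector of length $\sigma>0$, then
\begin{equation}\label{eq:HM}
E-|P^\perp|\ge-\Bigl(\frac{4\pi}{n\sigma}\Bigr)^n|T|,
\end{equation}
where $P^\perp$ is the component of $P$ orthogonal to $\Lambda_0$.
\item If $\Lambda_0=0$, then $E\ge|P|$.
\end{enumerate}
\end{thm}

Part (1) contains the setting of the conjecture, $M=\R^2\times T^{n-2}$, with $\sigma$ the length of the circle at infinity that bounds in $M$. The AdS soliton is
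\[
g=\frac{1}{z^2}\Bigl(\frac{dz^2}{1-z^n}+(1-z^n)\,dx_1^2+dx_2^2+\dots+dx_{n-1}^2\Bigr),\qquad k=0,
\]
where $0<z\le1$ and $x_1$ has period $4\pi/n$. After rescaling the coordinates and taking a quotient, it gives equality in \eqref{eq:HM} for every flat torus and every primitive generator of $\Lambda_0$.

\begin{rk}
When $n=3$, one of the two cases always occurs. Indeed, if $\Lambda_0\ne0$, the loop theorem provides a compressing disc, and intersection with this disc is a homomorphism $\pi_1(M)\to\mathbb Z$ that is nonzero on $\Lambda$.
\end{rk}

We turn to the second problem. An \emph{asymptotically anti-de Sitter end} has a round sphere at infinity. It has an energy $E$, a center of mass $C\in\R^n$, a momentum $P\in\R^n$, and an angular momentum $\mathbf J$, which is a $2$-form on $\R^n$.

\begin{thm}[Anti-de Sitter positive energy theorem]\label{thm:AdS}
Let $(M^n,g,k)$, $n\ge3$, be a complete initial data set which satisfies the DEC and has at least one asymptotically anti-de Sitter end. Then
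\begin{equation}\label{eq:AdS}
E+C\cdot a+P\cdot b+\mathbf J(a,b)\ge0
\end{equation}
for all orthonormal $a,b\in\R^n$. In particular, $E\ge|C|$, $E\ge|P|$, and $E\ge|\mathbf J(a,b)|$.
\end{thm}

The left side of \eqref{eq:AdS} is the charge of a null translation of a Poincar\'e patch. We make the data periodic in that patch and apply Theorem \ref{thm:HM}. This creates a cusp, so extra ends appear even if $M$ has none. The case $k=0$ is the hyperbolic positive mass inequality, which is known in all dimensions \cite{HKLZ,Ts}. Riemannian versions of Theorem \ref{thm:HM}(2) for $n\le7$ go back to \cite{ACG,CGNP}. None of these results is used here.

\begin{rk}[Limitations]
We do not treat the equality cases, so the uniqueness part of the Horowitz--Myers conjecture is not addressed. We assume decay at the rate $z^n$ of the model solutions, which is more than is needed to define the charges. Finally, \eqref{eq:AdS} bounds each principal angular momentum by $E$, whereas on a spin manifold their sum is bounded by $E$ \cite{CMT}. The two bounds differ only if $n\ge4$ and there is rotation in at least two planes. We do not know whether the stronger one needs the spin assumption.
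\end{rk}

The proof of Theorem \ref{thm:HM} slices $M$ down to a surface. The first slice is a MOTS asymptotic to a vertical hyperplane, as in the work of Eichmair, Huang, Lee, and Schoen \cite{EHLS} on asymptotically flat data. All that remains of $k$ on this slice is a $1$-form $X$, which need not be closed. The later slices solve $H+X(\nu)=0$. Neither equation is variational, and in the spirit of \cite[Section 6]{LLU} we treat both with the regularized Jang equation of \cite{SY,E}. Steep linear boundary values produce a nested family of slices, and an averaging argument selects one on which the energy does not increase. This is a version of the choice of height in \cite{EHLS}. The descent to a weighted surface and the monotonicity formula used on it are due to Brendle and Hung \cite{BH1,BH2}.

In high dimensions the slices may be singular. The idea of blowing up the singular set by a superharmonic function comes from \cite{BHHSZ,BW}; see also \cite{BZ}. Here we must also preserve a sharp constant. We therefore keep the induced metric throughout the descent, and only record a function $\omega$ for which $e^{2\omega}g$ is complete and $|d\omega|$ is controlled by the curvature. The conformal change is made once, in dimension two, where it costs no second derivatives of $\omega$.

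\section{Asymptotic analysis on the distinguished end}\label{sec:prelim}

The integer $n\ge3$ is fixed throughout. Unless stated otherwise, manifolds are smooth, connected, and without boundary. The mean curvature with respect to a unit normal $\nu$ is $H=\Div\nu$, and $\avg$ denotes a mean value.

\begin{defn}
Let $T$ be a flat torus and $f$ a smooth function on $T\times(0,z_0]$. We write $f=O_\infty(z^s)$ if $z^{|I|}|\partial^If|\le C_Iz^s$ for all multi-indices $I$. For $0<\alpha<1$, we write $f\in\cA_\alpha$ if $z^{-n}f$ is bounded and its first derivatives are $O_\infty(z^{\alpha-1})$. Then $z^{-n}f$ extends H\"older continuously to $z=0$, and we denote its boundary value by $[f]$. We set $\cA=\bigcup_\alpha\cA_\alpha$.
\end{defn}

For example, $z^nf_0+O_\infty(z^{n+\alpha})$ lies in $\cA_\alpha$ if $f_0\in C^\infty(T)$. If $f\in\cA$, then $z\partial f\in\cA$ and $[z\partial_zf]=n[f]$. Below, $i$ runs over Euclidean coordinates on $T$, while the indices $a,b$ also include $z$.

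\begin{defn}
A \emph{toroidal end} of $(M^n,g,k)$ is a closed subset $\cE\cong T\times(0,z_0]$ on which $\gamma_{ab}:=z^2g_{ab}-\delta_{ab}$ and $z^2k_{ab}$ lie in $\cA$. We define
\[
e=n\sum_i[\gamma_{ii}]+(n-1)[\gamma_{zz}],\qquad p_i=-2[z^2k_{iz}],\qquad E=\int_Te,\qquad P_i=\int_Tp_i.
\]
\end{defn}

These are the usual charges without the factor $1/16\pi$. The soliton displayed above has $e=-1$.

\begin{defn}
Write hyperbolic space as the unit ball with metric $\bar g=\rho^{-2}\delta$, where $\rho=\frac12(1-|x|^2)$, and define $\cA$ with $\rho$ in place of $z$. An \emph{asymptotically anti-de Sitter end} is a closed subset $\cE\cong\{r_0\le|x|<1\}$ on which the components of $\gamma=\rho^2g-\delta$ and $\rho^2k$ lie in $\cA$. On the unit sphere $S$, let
\[
e=n\tr_S[\gamma]+(n-1)[\gamma](x,x),\qquad p=2[\rho^2k](x,\cdot)|_{TS}.
\]
The charges are
\[
E=\int_Se,\quad C_i=\int_Sx^ie,\quad P_i=\int_Sp(\nabla x^i),\quad \mathbf J_{ij}=\int_Sp(x^i\nabla x^j-x^j\nabla x^i).
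\]
\end{defn}

Next we describe the structure carried by the slices. For a Riemannian $m$-manifold with a $1$-form $X$, and for a tangent vector $Z$, put
\[
\cR_X(Z)=R_g-2\Div X-|X|^2-2X(Z)+(n-m)|Z|^2+n(n-1).
\]
We identify vectors and $1$-forms using the metric. We also set
\[
\Upsilon(t)=2t^2+2(n-1)t.
\]

\begin{defn}\label{def:adm}
Let $2\le m<n$. An \emph{admissible $m$-manifold} $(M^m,g,X,\omega)$ is a Riemannian manifold, not necessarily complete, with a smooth $1$-form $X$ and a smooth function $\omega\ge0$ such that:
\begin{enumerate}
\item there is a closed subset $\cE\cong T\times(0,z_0]$, with $T=\R^{m-1}/\Lambda$, on which $\omega=0$ and
\[
\gamma_{ab}:=z^2g_{ab}-\delta_{ab}\in\cA,\qquad \xi_a:=zX_a+(n-m)\delta_{az}\in\cA;
\]
\item the metric $e^{2\omega}g$ is complete;
\item $\cR_X(Z)>\Upsilon(|d\omega|)$ whenever $|Z|\le1$.
\end{enumerate}
We define $\Lambda_0$ as before, and we set $k=0$, $p=0$, and
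\[
e=n\sum_i[\gamma_{ii}]+(n-1)[\gamma_{zz}]+2[\xi_z].
\]
An \emph{admissible $n$-manifold} is a complete initial data set with a toroidal end and $\mu>|J|$. In this case we set $X=0$ and $\omega=0$.
\end{defn}

Let $\eta$ be the unit normal of a level set of $z$ which points toward $z=0$. Up to errors $o(z^n)$, this level set has
\[
H=(m-1)(1-\tfrac12\gamma_{zz})-\tfrac n2\sum_i\gamma_{ii},\qquad X(\eta)=(n-m)(1-\tfrac12\gamma_{zz})-\xi_z.
\]
Therefore
\begin{equation}\label{eq:He}
H+X(\eta)=n-1-\tfrac12z^ne+o(z^n).
\end{equation}

The following theorem is proved in Sections \ref{sec:slices} and \ref{sec:descent}.

\begin{thm}[Descent theorem]\label{thm:descent}
Let $M$ be an admissible $m$-manifold, $3\le m\le n$. Let $a\in\R^{m-1}$ be a unit vector orthogonal to $\Lambda_0$ such that $\Lambda'=\Lambda\cap a^\perp$ has rank $m-2$. For every $\ve>0$ there is an admissible $(m-1)$-manifold whose torus is $T'=a^\perp/\Lambda'$, whose kernel $\Lambda_0'$ is contained in $\Lambda_0$, and whose energy aspect $e'$ satisfies
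\[
\avg_{T'}e'\le\avg_T\bigl(e+p(a)\bigr)+\ve.
\]
\end{thm}

We need two preliminary lemmas. The first concerns the operator
\[
L_0=\Delta_{T'}+\partial_z^2-\frac{n-1}{z}\,\partial_z,
\]
where $T'$ is any flat torus.

\begin{lem}\label{lem:reg}
If $v=O(z^n)$ and $L_0v=O_\infty(z^{n-2+\alpha})$ on $T'\times(0,2z_0]$, where $0<\alpha<1$, then $v\in\cA_\alpha$ on $T'\times(0,z_0]$. The bounds depend only on those in the hypotheses.
\end{lem}

\begin{proof}
The bounded function $v_0=z^{-n}v$ satisfies
\[
\Bigl(\Delta_{T'}+\partial_z^2+\frac{n+1}{z}\,\partial_z\Bigr)v_0=O_\infty(z^{\alpha-2}).
\]
This operator is the Laplacian of $T'\times\R^{n+2}$, with $z$ the radius in the second factor. Since $v_0$ is bounded, the equation holds weakly across $z=0$. Let $N$ be the dimension of this product. The integral of $z^{\alpha-2}$ over a ball of radius $r\le1$ is at most $Cr^{N+\alpha-2}$. We differentiate Green's representation formula, treat the ball of radius $z/2$ directly, and sum over dyadic annuli outside it. This gives $|\partial v_0|\le Cz^{\alpha-1}$. Interior estimates on balls of radius $z/2$ give the higher derivatives.
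\end{proof}

The second lemma makes the DEC strict. If $\tilde g=e^{2f}g$ and $\tilde k=e^fk$, then $\tilde J=e^{-f}(J+(n-1)k(\nabla f,\cdot))$. The formula for $R_{\tilde g}$ and the inequality $e^{2f}-1\ge2f$ give
\begin{equation}\label{eq:conf}
e^{2f}\bigl(\tilde\mu-|\tilde J|_{\tilde g}\bigr)\ge\mu-|J|+(n-1)\Bigl(-\Delta f+nf-|k||df|-\frac{n-2}2|df|^2\Bigr).
\end{equation}

\begin{lem}\label{lem:strict}
Let $(M^n,g,k)$ satisfy the DEC and have an end $\cE$ of either type. Write $\rho=z$ in the toroidal case. There is a smooth function $v>0$, constant outside $\cE$ and equal to $\rho^n-\rho^{n+1/2}$ near infinity, with the following property. For small $\ve>0$, the data $(e^{2\ve v}g,e^{\ve v}k)$ satisfy $\mu>|J|$ everywhere and $\mu-|J|\ge c\ve\rho^{n+1/2}$ on $\cE$, where $c>0$. Their charges differ from the original ones by $O(\ve)$.
\end{lem}

\begin{proof}
We have $\Delta\rho^s=s(s-n+1)\rho^s+O(\rho^{s+1})$. So $\beta=\rho^n-\rho^{n+1/2}$ satisfies $-\Delta\beta+n\beta\ge c\rho^{n+1/2}$ for small $\rho$. Let $\chi$ be smooth, concave, and nondecreasing, with $\chi(t)=t$ near $0$ and $\chi$ constant beyond a small value of $t$. Put $v=\chi(\beta)$, extended by a constant. Then
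\[
-\Delta v+nv-|k||dv|-\tfrac{n-2}2|dv|^2\ge\chi'(\beta)\bigl(c\rho^{n+1/2}-C\rho^{2n}\bigr)+n\bigl(\chi(\beta)-\beta\chi'(\beta)\bigr).
\]
The last term is nonnegative, and it is positive where $\chi'<1$. Now apply \eqref{eq:conf} with $f=\ve v$. The aspect $e$ increases by $2\ve(n^2-1)$, and $p$ is unchanged.
\end{proof}

\section{Construction of the slices}\label{sec:slices}

Assume the hypotheses of Theorem \ref{thm:descent}. Replace $M$ by its cover with fundamental group $\Lambda/\Lambda_0$. The end lifts isometrically, and the cover is admissible and orientable. Let $x$ be the linear coordinate on $\R^{m-1}$ in the direction $a$. It vanishes on $\Lambda_0$, so $dx$ extends from $\cE$ to a closed $1$-form on $M$.

Let $\tilde M$ be the infinite cyclic cover on which this form is exact, and denote the primitive by $x$. The preimage of $\cE$ is $\R\times T'\times(0,z_0]$, with coordinates $(x,y,z)$. Fix $\alpha$ such that all the asymptotic conditions hold in $\cA_\alpha$.

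For a tangent vector $V$ with $|V|\le1$, and for a hypersurface with unit normal $\nu$, set
\[
\Psi(V)=\tr k-k(V,V)+X(V),\qquad\theta=H+\Psi(\nu).
\]
When $m=n$, the equation $\theta=0$ describes a MOTS. On the end, for every $m$,
\begin{equation}\label{eq:model}
\theta=zH_\delta-(n-1)\,dz(\nu_\delta)+O\bigl(z^n(1+z|A_\delta|)\bigr),
\end{equation}
where $\nu_\delta$, $H_\delta$, and $A_\delta$ are the Euclidean normal, mean curvature, and second fundamental form.

We call a set $\Omega$ \emph{almost minimizing} if, for each precompact open set $U$,
\[
\operatorname{Per}(\Omega;U)\le\operatorname{Per}(\Omega';U)+C_U|\Omega\triangle\Omega'|\qquad\text{whenever }\Omega\triangle\Omega'\Subset U.
\]
We use the standard theory of such sets \cite[Part III]{Mag}, \cite[Appendix]{E}. In an $m$-manifold, $\partial\Omega$ is a $C^{1,\alpha'}$ hypersurface, for some $\alpha'>0$, outside a closed set of Hausdorff dimension at most $m-8$. It is regular where it is touched from one side by a smooth hypersurface. It is a single graph, with estimates, where $\Omega$ is close to a half-space. The class is closed under $L^1_\loc$ convergence with fixed constants $C_U$, and the convergence is then $C^{1,\alpha'}$ and single-sheeted near regular points of the limit.

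\begin{prop}\label{prop:family}
There are a set $I\subset\R$ with countable complement and almost minimizing sets $\Omega_s\subset\tilde M$, $s\in I$, with constants independent of $s$, such that:
\begin{enumerate}
\item $\Omega_s$ increases with $s$ and depends continuously on $s\in I$ in $L^1_\loc$;
\item the regular part of $\partial\Omega_s$ is smooth, and $\theta=0$ for the outer normal;
\item for some $z_1>0$, we have $\Omega_s\cap\{z\le z_1\}=\{x<s+U_s(y,z)\}$, where $U_s=O_\infty(z^n)$ uniformly in $s$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: The Jang equation.} Exhaust $M$ by smooth compact domains $D_j$ with $D_j\cap\cE=\{z\ge\epsilon_j\}$, where $\epsilon_j\to0$. Near the boundary components other than $\{z=\epsilon_j\}$, and outside $D_{j-1}$, alter the data so that $\Psi=0$ and the boundary is strictly mean convex. By \eqref{eq:model}, all of $\partial D_j$ then has $H>0$ and $\theta>0$ for the outer normal, and $\theta<0$ for the inner normal.

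Given $\lambda,\tau>0$, we look for a function $v$ on $D_j$ such that $f=\lambda x+v$ solves
\begin{equation}\label{eq:jang}
\cJ(f):=\Div V+\Psi(V)=\tau v,\qquad V=\frac{\nabla f}{\sqrt{1+|\nabla f|^2}},\qquad v|_{\partial D_j}=0.
\end{equation}
The function $f$ lives on the cover, but $V$ is defined on $D_j$.

Existence follows as in \cite{SY,E}. The maximum principle bounds $\tau|v|$. Let $d$ be the distance to $\partial D_j$. By the signs of $\theta$, for large $K$ the functions $\lambda x\pm Kd$ are barriers on a fixed collar, which bounds the gradient on the boundary. At an interior maximum of $|\nabla f|$, differentiating the equation along $\nabla f$ gives $\tau|\nabla f|^2\le C(1+|\nabla f|)$. These estimates are uniform when $(\lambda,\Psi)$ is replaced by $(t\lambda,t\Psi)$, $0\le t\le1$, and the linearization is invertible because $\tau>0$. The continuity method gives a smooth solution.

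We take $\tau=\lambda^{-2}$, let $\lambda=\lambda_j\to\infty$ sufficiently fast, and write $w_j=f/\lambda$.

\emph{Step 2: A bound near infinity.} Work on the universal cover of the end, and fix $q\in\R^{m-1}$. The Euclidean spheres of radius $r$ centered at $(q,-r/2)$ foliate the upper half-space and so define a function $r$. It satisfies $r\ge|x-x(q)|$ and $r(q,z)=2z$. For the outer normal of these caps,
\[
zH_\delta-(n-1)\,dz(\nu_\delta)=(m-n)\frac zr-\frac{n-1}2.
\]
By \eqref{eq:model}, there is $r_1>0$, independent of $q$, such that the caps with $r\le r_1$ have $\theta\le-\frac12$ for the outer normal and $\theta\ge\frac12$ for the inner normal.

Let $\phi(r)=rr_1/(r_1-r)$ and $f_\pm=\lambda(x(q)\pm\phi(r))$. Since $\phi'\ge1$ and $\phi''/(\phi')^3$ is bounded, we have $\pm\cJ(f_\pm)<0$ on $\{r<r_1,\ z\ge\epsilon_j\}$ if $\lambda_j$ is large. Also $f_-\le\lambda x\le f_+$, and $f_\pm\to\pm\infty$ as $r\to r_1$. The maximum principle gives $f_-\le f\le f_+$. Evaluating directly above $q$, we obtain
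\begin{equation}\label{eq:wedge}
|w_j-x|\le4z\qquad\text{for }\epsilon_j\le z\le r_1/4.
\end{equation}

\emph{Step 3: The limit.} Multiply \eqref{eq:jang} by $\zeta\arctan w_j$, where $\zeta\ge0$ has compact support in $\tilde M$, and integrate by parts. On $\spt\zeta$ we have
\[
\tau v\arctan w_j=\lambda^{-1}(w_j-x)\arctan w_j\ge-C,\qquad \langle V,\nabla w_j\rangle\ge|\nabla w_j|-\lambda^{-1}.
\]
Hence $\arctan w_j$ is bounded in $BV_\loc$. After passing to a subsequence, $w_j$ converges almost everywhere to a function $w:\tilde M\to[-\infty,\infty]$. Let $I$ be the set of $s$ such that $\{w=s\}$ has measure zero, and put $\Omega_s=\{w<s\}$. This gives (1).

For $s\in I$, the supergraphs $E_j=\{t>f-\lambda s\}\subset\tilde M\times\R$ converge to $\Omega_s\times\R$ in $L^1_\loc$. Extend the outer unit normal of $E_j$ to be independent of $t$. Its divergence is $\tau v-\Psi(V)$. On $E_j$ we have $\tau v<\tau t+\lambda^{-1}(s-x)$, and on the complement we have the reverse inequality. The right side tends to zero locally uniformly.

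The divergence theorem now shows that $E_j$ is almost minimizing, with constants $\sup|\Psi|+o(1)$. Hence so are $\Omega_s\times\R$ and $\Omega_s$. The mean curvature of $\partial E_j$ is $-\Psi(V)+o(1)$. Passing to the limit at regular points, and applying elliptic regularity, we obtain (2).

\emph{Step 4: Asymptotics.} By \eqref{eq:wedge}, for small $z$ the set $\Omega_s$ contains $\{x<s-4z\}$ and misses $\{x>s+4z\}$. For the rest of this section let $\beta=z^n-z^{n+\alpha/2}$, so that
\begin{equation}\label{eq:beta}
L_0\beta=-c_0z^{n-2+\alpha/2},\qquad c_0=\tfrac\alpha2\bigl(n+\tfrac\alpha2\bigr).
\end{equation}
For small $z_2$, define $K\ge1$ by $K\beta(z_2)=5z_2$. On $(0,z_2]$ we have $\beta''>0$, and $K\beta'$ and $Kz\beta''$ are bounded independently of $z_2$. By \eqref{eq:model} and \eqref{eq:beta}, the graphs $x=s\pm(t+K\beta(z))$, oriented toward increasing $x$, satisfy
\[
\pm\theta\ge cKz^{n-1+\alpha/2}-Cz^n>0
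\]
if $z_2$ is small. Decrease $t$ from a large value. A first contact with $\partial\Omega_s$ for some $t>0$ would occur at a regular point with $0<z<z_2$, contrary to the maximum principle. So $|x-s|\le Kz^n$ on $\partial\Omega_s\cap\{z\le z_2\}$.

On balls of radius comparable to $z$, rescaled to unit size, $\Omega_s$ is thus within $O(z^{n-1})$ of a half-space. Regularity theory and Schauder estimates give (3).
\end{proof}

We now choose a slice. The family may jump as $s$ varies, but jumps turn out to have a favorable sign.

\begin{prop}\label{prop:choice}
For every $\ve>0$ there is $s\in I$ with the following property. Let $\Sigma$ be the component of the regular part of $\partial\Omega_s$ which contains the graph of $s+U_s$. There is a smooth function $\varphi>0$ on $\Sigma$ such that the first variation of $\theta$ in the direction $\varphi\nu$ vanishes. Near infinity, $\varphi=\psi\,g(\partial_x,\nu)$, where $\psi-1\in\cA$ and
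\begin{equation}\label{eq:choice}
\avg_{T'}\Bigl(\bigl(e+p(a)\bigr)(s,\cdot)+2n[\psi-1]\Bigr)\le\avg_T\bigl(e+p(a)\bigr)+\ve.
\end{equation}
\end{prop}

\begin{proof}
For a graph $x=u(y,z)$, the equation $\theta=0$ has the form
\begin{equation}\label{eq:graph}
L_0u=\frac{u_au_bu_{ab}}{1+|\partial u|^2}+A^{ab}u_{ab}+z^{-1}B.
\end{equation}
Here $A^{ab}$ and $B$ are smooth functions of $\partial u$ and of $(\gamma,z\partial\gamma,z^2k,\xi)$, and they vanish when the latter quantities do. So they are $O_\infty(z^n)$, and their partial derivatives in $x$ are $O_\infty(z^{n-1+\alpha})$.

For $u_s=s+U_s$, the right side of \eqref{eq:graph} is $O_\infty(z^{n-1})$. By Lemma \ref{lem:reg}, $U_s\in\cA$. We obtain a bounded function
\[
F(s)=\avg_{T'}[U_s],\qquad s\in I.
\]

Let $s,s+h\in I$ with $h>0$, and put $D=(u_{s+h}-u_s)/h$. Then $D\ge0$, and $D\to1$ as $z\to0$. Subtracting the two equations gives $LD=0$, where
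\begin{equation}\label{eq:L}
L=L_0+O_\infty(z^n)\,\partial^2+O_\infty(z^{n-1})\,\partial+O_\infty(z^{n-2+\alpha}),
\end{equation}
uniformly in $s$ and $h$. By \eqref{eq:beta}, there is a fixed $z_3>0$ such that $L\beta<-|L1|$ for $z\le2z_3$. In particular $1+\beta$ is a positive supersolution, so $L$ obeys the comparison principle there. On $\{z\le z_3\}$ we conclude that
\begin{equation}\label{eq:Dbound}
1-\frac{\beta}{\beta(z_3)}\le D\le1+\Bigl(1+\max_{z=z_3}D\Bigr)\frac{\beta}{\beta(z_3)}.
\end{equation}

The lower bound shows that $F(s)+s/\beta(z_3)$ is nondecreasing. Therefore $F$ is differentiable almost everywhere, and for $s_1<s_2$ in $I$,
\[
\int_{s_1}^{s_2}F'(s)\,ds\le F(s_2)-F(s_1)\le C.
\]
The function $s\mapsto\avg_{T'}(e+p(a))(s,\cdot)$ is periodic, with mean $\avg_T(e+p(a))$. Taking $s_2-s_1$ large, we find that
\begin{equation}\label{eq:goodS}
\avg_{T'}\bigl(e+p(a)\bigr)(s,\cdot)+2nF'(s)<\avg_T\bigl(e+p(a)\bigr)+\ve
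\end{equation}
for a set of $s$ of positive measure. Fix $y_0\in T'$, and choose such an $s$ at which the monotone function $s\mapsto u_s(y_0,z_3)$ is also differentiable.

Let $h\downarrow0$ with $s+h\in I$. By the Harnack inequality, $\max_{z=z_3}D$ stays bounded. Then \eqref{eq:Dbound} and Schauder estimates give $D-1=O_\infty(z^n)$ uniformly. By \eqref{eq:L} and Lemma \ref{lem:reg}, $D-1$ is bounded in $\cA_\alpha$. Along a subsequence, $D$ converges to a function $\psi$ with $\psi-1\in\cA_\alpha$, and $[D-1]\to[\psi-1]$ uniformly. Hence $\avg_{T'}[\psi-1]=F'(s)$, and \eqref{eq:goodS} gives \eqref{eq:choice}.

Over each compact subset of $\Sigma$, the hypersurface $\partial\Omega_{s+h}$ is eventually the normal graph of a function $\varphi_h\ge0$ which tends to zero smoothly. It solves a linear elliptic equation whose coefficients converge to those of the linearization of $\theta$. Near infinity, $\varphi_h/h$ converges locally to $\psi\,g(\partial_x,\nu)>0$. Since $\Sigma$ is connected, the Harnack inequality shows that a subsequence of $\varphi_h/h$ converges on all of $\Sigma$ to the required function $\varphi$.
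\end{proof}

\section{Proof of the descent theorem, Theorem \ref{thm:descent}}\label{sec:descent}

Let $\Sigma$ and $\varphi$ be as in Proposition \ref{prop:choice}. On $\Sigma$ define the $1$-forms
\[
Y=d\log\varphi-k(\nu,\cdot)|_\Sigma,\qquad X_1=X|_\Sigma+Y.
\]
On $\tilde M$ define a continuous positive function
\[
Q=\begin{cases}2(\mu-|J|)&\text{if }m=n,\\ \min_{|Z|\le1}\cR_X(Z)-\Upsilon(|d\omega|)&\text{if }m<n.\end{cases}
\]
We write $\cR^\Sigma$ for the expression $\cR$ formed on $\Sigma$, whose dimension is $m-1$.

\begin{lem}\label{lem:curv}
For every vector $Z$ tangent to $\Sigma$ with $|Z|\le1$,
\[
\cR^\Sigma_{X_1}(Z)\ge Q+\Upsilon(|d\omega|)+|Y-Z|^2.
\]
\end{lem}

\begin{proof}
Let $A$ be the second fundamental form of $\Sigma$. Suppose first that $m=n$, and put $W=k(\nu,\cdot)|_\Sigma$. The first variation formula for a MOTS \cite{AMS}, written with our $\mu$, gives
\begin{align*}
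0={}&-\Delta_\Sigma\varphi+2\langle W,d\varphi\rangle+\bigl(\Div_\Sigma W-|W|^2\bigr)\varphi\\
&+\bigl(\tfrac12R_\Sigma+\tfrac12n(n-1)-\mu-J(\nu)-\tfrac12|A+k|_\Sigma|^2\bigr)\varphi.
\end{align*}
Dividing by $\varphi$, we get
\[
R_\Sigma+n(n-1)-2\Div_\Sigma Y-2|Y|^2\ge2(\mu-|J|).
\]
Adding $|Y-Z|^2$ to both sides proves the claim.

Now suppose that $m<n$. Then $H=-X(\nu)$, and the linearized equation is
\[
\Div_\Sigma Y+|Y|^2+\langle X,Y\rangle=-|A|^2-\Ric(\nu,\nu)+(\nabla_\nu X)(\nu).
\]
We also have
\begin{align*}
R_g&=R_\Sigma+2\Ric(\nu,\nu)+|A|^2-H^2,\\
\Div X&=\Div_\Sigma(X|_\Sigma)+HX(\nu)+(\nabla_\nu X)(\nu).
\end{align*}
Combining these three identities yields
\[
R_\Sigma-2\Div_\Sigma X_1-|X_1|^2=R_g-2\Div X-|X|^2+|A|^2+|Y|^2.
\]
Hence $\cR^\Sigma_{X_1}(Z)=\cR_X(Z)+|A|^2+|Y-Z|^2$, and the claim follows.
\end{proof}

The square $|Y-Z|^2$ will pay for the singular set $\mathcal S=\overline\Sigma\setminus\Sigma$, where the closure is taken in $\tilde M$. This set is closed and does not meet $\{z\le z_1\}$. Its Hausdorff dimension is at most $d-7$, where $d=m-1=\dim\Sigma$.

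\begin{lem}\label{lem:G}
There is a smooth function $G\ge1$ on $\Sigma$, equal to $1$ near infinity in the distinguished end, such that
\begin{equation}\label{eq:G}
\Delta_\Sigma G+(|X|+n+1)|dG|\le\tfrac12Q,
\end{equation}
and such that every curve in $\Sigma$ converging to a point of $\mathcal S$ has infinite length in the metric $Gg$.
\end{lem}

\begin{proof}
If $\mathcal S$ is empty, take $G=1$. Otherwise $d\ge7$, and we put $\kappa=d-\frac52$. Write $\mathcal S$ as a union of compact sets $\mathcal S_i$, $i\ge1$, with precompact neighborhoods $N_i\subset\tilde M$ which form a locally finite family and avoid $\{z\le z_1\}$.

For $q\in\mathcal S_i$, let $r$ be the distance from $q$ in $\tilde M$. The mean curvature of $\Sigma$ is bounded in $N_i$, so for small $r$,
\[
\Delta_\Sigma r^{-\kappa}=\kappa r^{-\kappa-2}\bigl((\kappa+2)|\nabla^\Sigma r|^2-d+O(r)\bigr)\le-\tfrac\kappa4r^{-\kappa-2}.
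\]
This dominates any fixed multiple of $|dr^{-\kappa}|$. Cut off $r^{-\kappa}$ at a small radius depending only on $i$. We obtain functions $K_q\ge0$ which are supported in $N_i$, equal $r^{-\kappa}$ near $q$, and satisfy
\[
\Delta_\Sigma K_q+(|X|+n+1)|dK_q|\le C_i\qquad\text{on }\Sigma,
\]
uniformly for $q\in\mathcal S_i$.

We have $\kappa-2>d-7$. So for each $l\ge1$ we can cover $\mathcal S_i$ by finitely many open balls, with centers $q_{ilj}\in\mathcal S_i$ and radii $r_{ilj}$, such that $\sum_jr_{ilj}^{\kappa-2}\le2^{-l}$. Choose $\ve_i>0$ with $\ve_iC_i\le2^{-i-1}\inf_{N_i}Q$, and set
\[
G=1+\sum_i\ve_i\sum_{l,j}r_{ilj}^{\kappa-2}K_{q_{ilj}}.
\]
The sum converges smoothly on compact subsets of $\Sigma$, and \eqref{eq:G} holds.

Suppose that a curve converges to a point of $\mathcal S_i$. For large $l$, any given final segment of it crosses an annulus centered at some $q_{ilj}$ with radii $r_{ilj}$ and $2r_{ilj}$. On this annulus $G\ge2^{-\kappa}\ve_ir_{ilj}^{-2}$. So every final segment has length at least $(2^{-\kappa}\ve_i)^{1/2}$ in $Gg$, and the total length is infinite.
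\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Give $\Sigma$ the induced metric, and set
\[
B=\tfrac12\,d\log G,\qquad X'=X_1+B,\qquad e^{2\omega'}=\tfrac12\bigl(e^{2\omega}+G\bigr).
\]
Then $\omega'\ge0$, and $\omega'=0$ near infinity in the distinguished end. We check the conditions of Definition \ref{def:adm}.

A curve in $\Sigma$ of finite length for $e^{2\omega'}g$ has finite length for $e^{2\omega}g$, so it converges in $\tilde M$. By Lemma \ref{lem:G}, the limit is not in $\mathcal S$. This proves condition (2).

Next, $-2\Div_\Sigma B=-G^{-1}\Delta_\Sigma G+4|B|^2$. Hence
\[
\cR^\Sigma_{X'}(Z)=\cR^\Sigma_{X_1}(Z)-\frac{\Delta_\Sigma G}G+3|B|^2-2\langle B,Y-Z\rangle-2\langle B,X+2Z\rangle.
\]
We apply Lemma \ref{lem:curv}, the inequality $|Y-Z|^2-2\langle B,Y-Z\rangle\ge-|B|^2$, and then \eqref{eq:G} together with $2|B|=|dG|/G$. For $|Z|\le1$ this gives
\begin{align*}
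\cR^\Sigma_{X'}(Z)&\ge Q+\Upsilon(|d\omega|)-\frac{\Delta_\Sigma G}G+2|B|^2-2(|X|+2)|B|\\
&\ge\tfrac12Q+\Upsilon(|d\omega|)+\Upsilon(|B|).
\end{align*}
At each point $d\omega'$ is a convex combination of $d\omega|_\Sigma$ and $B$. So $\Upsilon(|d\omega'|)\le\Upsilon(|d\omega|)+\Upsilon(|B|)$, which proves condition (3).

On the end of $\Sigma$ we use the coordinates $(y,z)$, and we evaluate the ambient boundary values at $x=s$. Note that $|\partial U_s|^2=O_\infty(z^{2n-2})$ and $2n-2\ge n+1$. It follows that $\gamma'_{ab}\in\cA$ with $[\gamma'_{ab}]=[\gamma_{ab}]$. Since $g(\partial_x,\nu)=|d(x-u_s)|^{-1}$, we also have
\[
z\varphi-1\in\cA,\qquad[z\varphi-1]=[\psi-1]+\tfrac12[\gamma_{xx}].
\]
Consequently $\xi'_a\in\cA$, which proves condition (1), and
\[
[\xi'_z]=[\xi_z]+n[\psi-1]+\tfrac n2[\gamma_{xx}]-[z^2k_{xz}].
\]
Therefore $e'=e+p(a)+2n[\psi-1]$, and \eqref{eq:choice} is the required energy inequality. Finally, a loop which is contractible in $\Sigma$ is contractible in $M$, so $\Lambda_0'\subset\Lambda_0$.
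\end{proof}

\section{The two-dimensional inequality}\label{sec:2D}

We now carry out the conformal change. Define
\[
\Phi(t)=\begin{cases}\frac{n-2}{n-1}\,t^2+n(n-1)&\text{if }0\le t\le n-1,\\[2pt] \frac32t^2+\frac12(n-1)^2&\text{if }t\ge n-1.\end{cases}
\]
This function is continuous, and $\Phi(t)/t^2$ is decreasing.

\begin{lem}\label{lem:conf2}
Let $(\Sigma,g,X,\omega)$ be an admissible $2$-manifold. Put $\hat g=e^{2\omega}g$ and $\hat X=X-d\omega$, and let $\hat K$ be the Gauss curvature of $\hat g$. Then, for every tangent vector $V$,
\begin{equation}\label{eq:2D}
\hat K-\Div_{\hat g}\hat X\ge\hat X(V)-\tfrac12\Phi(|V|_{\hat g}).
\end{equation}
\end{lem}

\begin{proof}
Let $W=e^{2\omega}V$ and $t=|W|_g=e^\omega|V|_{\hat g}$. Apply condition (3) with $Z=W/\max(t,n-1)$, and use
\[
|X|^2\ge2X(W-Z)-|W-Z|^2,\qquad 2t|d\omega|\le\Upsilon(|d\omega|)+\tfrac12(t-n+1)_+^2.
\]
This gives
\[
R_g-2\Div X\ge2\hat X(W)-\Bigl(|W-Z|^2+(n-2)|Z|^2+n(n-1)+\tfrac12(t-n+1)_+^2\Bigr).
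\]
For $t\le n-1$, the expression in parentheses equals $\Phi(t)$. For $t=n-1+u$ with $u\ge0$, it equals $2(n-1)^2+2(n-2)u+\frac32u^2$, which is at most $\Phi(t)$. In dimension two,
\[
2\hat K-2\Div_{\hat g}\hat X=e^{-2\omega}(R_g-2\Div X).
\]
Since $\omega\ge0$, we have $e^{-2\omega}\Phi(t)\le\Phi(|V|_{\hat g})$, and \eqref{eq:2D} follows.
\end{proof}

The next argument adapts the monotonicity formula of \cite{BH1} to noncompact surfaces and to $1$-forms that are not closed.

\begin{prop}\label{prop:2D}
Consider an orientable admissible $2$-manifold whose circle $T$ has length $\ell$. Then
\[
\avg_Te\ge-\Bigl(\frac{4\pi}{n\ell}\Bigr)^n.
\]
If $\Lambda_0\ne\Lambda$, then $\avg_Te\ge0$.
\end{prop}

\begin{proof}
We work with $\hat g$ and $\hat X$, and drop the hats. Remove $\{z<\epsilon\}$ from the end. What remains is a complete surface $\Sigma_\epsilon$ bounded by a circle $\Gamma$, with outer normal $\eta$ and geodesic curvature $H$. Let $d$ be the distance to $\Gamma$, and put $l=\sup d$ and $D_s=\{d\le s\}$. Define
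\begin{gather*}
L(s)=\operatorname{length}\{d=s\},\qquad B(s)=-\int_{\{d=s\}}X(\nabla d),\\
A(s)=\int_\Gamma\bigl(H+X(\eta)\bigr)+\int_{D_s}(K-\Div X).
\end{gather*}

We use the Fiala--Hartman theorem \cite{Ha}, \cite[Chapter 4]{SST}. For almost every $s\in(0,l)$, the set $D_s$ is a compact surface with piecewise smooth boundary $\Gamma\cup\{d=s\}$. Moreover, in the sense of distributions,
\[
L'(s)\le2\pi\chi(D_s)-\int_\Gamma H-\int_{D_s}K.
\]
Here $\chi(D_s)\le0$, because $D_s$ is connected and has at least two boundary components. The divergence theorem then gives $L'\le B-A$. On the other hand, the coarea formula and \eqref{eq:2D} with $V=-t\nabla d$ give $A'\ge tB-\frac12\Phi(t)L$ for every $t\ge0$.

Let $t(s)\ge0$ solve $t'=t^2-\frac12\Phi(t)$. Combining the two inequalities, we obtain
\begin{equation}\label{eq:mono}
(A-tL)'\ge t\,(A-tL).
\end{equation}
Write $A_0=A(0)$ and $L_0=\operatorname{length}\Gamma$.

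Suppose that $\Sigma_\epsilon$ is noncompact, so that $l=\infty$. Take any $t(0)>n-1$. Then $t'=\frac14(t^2-(n-1)^2)$, so $t$ blows up at a finite time $s_*$, and $\int_0^{s_*}t\,ds=\infty$. The function $A-tL$ is at most $A$, which is bounded on $[0,s_*]$ by completeness. So \eqref{eq:mono} forces $A_0\le t(0)L_0$. Letting $t(0)\downarrow n-1$, we get $A_0\le(n-1)L_0$.

Suppose that $\Sigma_\epsilon$ is compact. Take $t(s)=(n-1)\tanh\frac{n(l-s)}2$ and put $F=\tanh\frac{nl}2$. By Gauss--Bonnet, $A(s)\to2\pi\chi(\Sigma_\epsilon)$ as $s\to l$. Integrating \eqref{eq:mono} gives
\[
A_0-(n-1)FL_0\le2\pi\chi(\Sigma_\epsilon)\,(1-F^2)^{\frac{n-1}n}.
\]
If $\Sigma_\epsilon$ is not a disc, we again have $A_0\le(n-1)L_0$. If it is a disc, then $\Lambda_0=\Lambda$. In that case we put $u^n=2(1-F)\ge1-F^2$ and find
\[
A_0-(n-1)L_0\le2\pi u^{n-1}-\frac{n-1}2L_0u^n\le\frac{L_0}2\Bigl(\frac{4\pi}{nL_0}\Bigr)^n,
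\]
since the middle expression is largest at $u=4\pi/(nL_0)$.

Finally, $L_0=\ell\epsilon^{-1}(1+o(1))$, and \eqref{eq:He} gives
\[
A_0-(n-1)L_0=-\tfrac12\epsilon^nL_0\bigl(\avg_Te+o(1)\bigr).
\]
Letting $\epsilon\to0$ proves both claims.
\end{proof}

\section{Proofs of the positive energy theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:HM}]
By Lemma \ref{lem:strict}, we may assume that $\mu>|J|$. Set $\sigma=\infty$ in case (2). Let $a$ be a unit vector orthogonal to $\Lambda_0$ and parallel to a vector of the dual lattice. Apply Theorem \ref{thm:descent} with this $a$.

The kernel of the resulting manifold has rank at most one. So if its dimension is at least three, a suitable direction exists and we can descend again. After $n-2$ steps we reach an admissible $2$-manifold, which is orientable by construction. Its mean energy aspect is at most
\[
\frac{E+P\cdot a}{|T|}+(n-2)\ve.
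\]
If the generator of its lattice is contractible, then that generator lies in $\Lambda_0$ and has length at least $\sigma$. In either case, Proposition \ref{prop:2D} and the limit $\ve\to0$ give
\[
E+P\cdot a\ge-\Bigl(\frac{4\pi}{n\sigma}\Bigr)^n|T|.
\]
The allowed vectors $a$ are dense in the unit sphere of $\Lambda_0^\perp$. Both parts of the theorem follow.
\end{proof}

For Theorem \ref{thm:AdS} we need a density argument, which makes the data exactly hyperbolic near one point at infinity before restoring the DEC. Related reductions appear in \cite{ACG,CD}.

\begin{proof}[Proof of Theorem \ref{thm:AdS}]
By Lemma \ref{lem:strict}, we may assume that $\mu>|J|$ everywhere and that
\begin{equation}\label{eq:margin}
\mu-|J|\ge c\rho^{n+1/2}\qquad\text{on }\cE.
\end{equation}
Put $u=1+a\cdot x$ on $S$. Introduce upper half-space coordinates $(y,z)$ in which the point $-a$ is at infinity. We choose them so that on the boundary $y=(x-(a\cdot x)a)/u$, with first coordinate $y_1=(b\cdot x)/u$. Then $\rho$ is comparable to $z/(1+|y|^2+z^2)$. On the boundary,
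\[
|dy|^2=u^{-2}g_S,\qquad\frac\rho z=u,\qquad\partial_{y_1}=u\,\nabla(b\cdot x)-(b\cdot x)\nabla u.
\]
The aspects computed in the new coordinates are therefore $\tilde e=u^ne$ and $\tilde p_1=u^{n-1}p(\partial_{y_1})$, and
\begin{equation}\label{eq:charge}
\int_{\R^{n-1}}(\tilde e+\tilde p_1)\,dy=\int_S\bigl(ue+p(\partial_{y_1})\bigr)=E+C\cdot a+P\cdot b+\mathbf J(a,b).
\end{equation}

Fix a cutoff function $0\le\chi\le1$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For large $R$, define on $\cE$
\[
\chi_R=\chi(|y|/R)\,\chi(z/R),\qquad g_R=\bar g+\chi_R(g-\bar g),\qquad k_R=\chi_Rk.
\]
Leave the data unchanged outside $\cE$. Discard the part of $\cE$ outside the box $\{|y_i|\le3R\}$, and identify opposite faces.

The result is a complete initial data set $M_R$. It has a toroidal end over the cubical torus $T_R$ of side $6R$, and a cusp where $z\to\infty$. Topologically, $M_R$ is $T_R\times(0,\infty)$ with a ball replaced by $M\setminus\cE$. Collapsing that piece gives a map $M_R\to T_R$ which is the projection on the end. Hence $\Lambda_0=0$.

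It remains to restore the DEC. Put $t=\min(z/R,1)$. In the transition region $\spt d\chi_R$ we have $\rho\le Ct/R$, and the first two $\bar g$-covariant derivatives of $\chi_R$ are $O(t)$. The densities of $(g_R,k_R)$ differ from $\chi_R(\mu,J)$ by terms containing these derivatives, and by terms quadratic in $(g-\bar g,k)$. So in this region
\begin{equation}\label{eq:defect}
\mu_R-|J_R|\ge-C_1R^{-n}t^{n+1}.
\end{equation}

The proof of Lemma \ref{lem:strict}, applied to $\bar g$, provides a positive function $v_0(z)$ with
\[
-\Delta_{\bar g}v_0+nv_0\ge c_1\min(z,1)^{n+1/2}.
\]
It equals $z^n-z^{n+1/2}$ near $0$ and is constant for large $z$. Let $\zeta$ be a fixed cutoff function which vanishes outside $\cE$ and equals $1$ on $\cE$ outside a compact collar of $\partial\cE$. We make the conformal change \eqref{eq:conf} with
\[
f=KR^{-n}\zeta\,v_0(z/R),\qquad K=2C_1/c_1.
\]
On the collar, $f\to0$ in $C^2$ as $R\to\infty$, so the strict DEC persists there. Where $\zeta=1$, the last parenthesis in \eqref{eq:conf} is at least
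\[
2C_1R^{-n}t^{n+1/2}-CR^{-n}t^n\rho^n\,\mathbf 1_{\spt\chi_R}-CR^{-2n}t^{2n}.
\]

Let $R$ be large. The third term is then less than a quarter of the first. In the transition region the same is true of the second term, and what is left outweighs \eqref{eq:defect}. Where $\chi_R=1$ we have $t\le CR\rho$, so the second term is at most $CR^{1/2-n}\rho^{n+1/2}$ and is absorbed by \eqref{eq:margin}. Thus $(M_R,e^{2f}g_R,e^fk_R)$ satisfies the DEC.

The conformal change adds $2(n^2-1)KR^{-2n}$ to the energy aspect. Theorem \ref{thm:HM}(2) therefore gives
\[
0\le\int_{\R^{n-1}}\chi(|y|/R)\,(\tilde e+\tilde p_1)\,dy+CR^{-n-1}.
\]
Letting $R\to\infty$ and using \eqref{eq:charge}, we obtain \eqref{eq:AdS}. The three remaining inequalities follow by adding \eqref{eq:AdS} for $(a,b)$ to \eqref{eq:AdS} for $(a,-b)$, $(-a,b)$, and $(-a,-b)$, respectively.
\end{proof}

\end{document}
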